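# Form boundedness of differential operators of arbitrary order with distributional coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient conditions for a differential operator of any order, with arbitrary distributional coefficients, to be bounded from $H^s_p(\mathbb R^n)$ to $H^{-t}_p(\mathbb R^n)$, for all $s,t>0$ and $1<p<\infty$. For $p=2$ the conditions can be checked on cubes. This extends the Maz'ya–Verbitsky criterion from order two to all orders, and it identifies exactly the singular perturbations of a strongly elliptic operator that preserve its form domain at small coupling. It also gives a capacitary description of all multipliers from $H^s_p$ to $H^{-t}_p$. The main new tool is a triangular truncation theorem for matrices indexed by a tree.

## 1. The problem and the results

Let
$$L=\sum_{|\alpha|\le N}a_\alpha\partial^\alpha,\qquad a_\alpha\in\mathcal D'(\mathbb R^n).$$
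Every expression $\sum D^\alpha c_{\alpha\beta}D^\beta$ with distributional coefficients can be written uniquely in this form. Put $\Lambda=(1-\Delta)^{1/2}$, $\|u\|_{H^s_p}=\|\Lambda^su\|_p$ and $H^s=H^s_2$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear. We ask when
$$|\langle Lu,v\rangle|\le C\|u\|_{H^s_p}\|v\|_{H^t_{p'}}\qquad(u,v\in C_c^\infty),$$
that is, when $L:H^s_p\to H^{-t}_p$ is bounded. The best constant is denoted by $\|L\|$. For $p=2$ and $s=t=m$, this is form boundedness with respect to $(-\Delta)^m$.

### Previous results

Neiman-zade and Shkalikov [NS] defined strongly elliptic operators $\sum D^\alpha c_{\alpha\beta}D^\beta$ of order $2m$ when each lower-order coefficient is a suitably small multiplier from $H^{m-|\beta|}$ to $H^{|\alpha|-m}$. They noted that these multiplier spaces are hard to describe, and gave sufficient conditions. The strongest necessary and sufficient conditions known to me are the following.

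- **General operators.** Maz'ya and Verbitsky [MV4] solved the problem for second-order operators with $s=t=1$ and $p=2$. They mention higher order and $L^p$ as natural extensions.
- **Multipliers with $p=2$ and $s=t$.** The cases $s=1$ and $s=1/2$ are in [MV1, MV2], and infinitesimal form boundedness for $s=1$ is in [MV3]. Cascante and Ortega [CO] treated $0<s<1$.
- **Multipliers with $p=2$ and $s\ne t$.** Lemarié-Rieusset and Gala [LG] gave a description by paraproducts.
- **Multipliers with general $p$.** Belyaev and Shkalikov [BS], extending work of Maz'ya and Shaposhnikova and others, settled the cases $s\ge t,\ s>n/p$ and $t\ge s,\ t>n/p'$.

### New results

The transpose of $L$ is $L'=\sum a'_\alpha\partial^\alpha$, where
$$a'_\beta=\sum_{\alpha\ge\beta}(-1)^{|\alpha|}\binom\alpha\beta\partial^{\alpha-\beta}a_\alpha .$$
When the coefficients are tempered, define
$$\Gamma_\alpha=\Lambda^{-t}a_\alpha,\quad \Gamma'_\alpha=\Lambda^{-s}a'_\alpha,\qquad 
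A=\sum_{|\alpha|<s}\Gamma_\alpha\partial^\alpha,\quad A'=\sum_{|\alpha|<t}\Gamma'_\alpha\partial^\alpha .$$
Fix a radial $\chi\in C_c^\infty$ equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. The space $\mathrm{bmo}$ consists of the BMO functions whose $L^1$ norms on unit cubes are uniformly bounded.

**Theorem 1.** *Let $s,t>0$ and $1<p<\infty$. Then $L:H^s_p\to H^{-t}_p$ is bounded if and only if its coefficients are tempered and the following hold.*

*(i)* $\displaystyle K(L):=\max_\alpha\sup_{\lambda\ge1}\lambda^{|\alpha|-s-t}\|\chi(D/\lambda)a_\alpha\|_\infty<\infty$.

*(ii) $\Gamma_\alpha\in\mathrm{bmo}$ for $|\alpha|=s$, and $\Gamma'_\alpha\in\mathrm{bmo}$ for $|\alpha|=t$.*

*(iii) The coefficients of $A$ lie in $L^p_{\rm loc}$, those of $A'$ lie in $L^{p'}_{\rm loc}$, and*
$$\|Au\|_p\le C\|u\|_{H^s_p},\qquad \|A'v\|_{p'}\le C\|v\|_{H^t_{p'}}\qquad(u,v\in C_c^\infty).$$

*The norm $\|L\|$ is comparable to the sum $\mathcal N(L)$ of $K(L)$, the norms in (ii), and the best constants $\|A\|,\|A'\|$ in (iii). The comparison constants depend only on $n,N,s,t,p,\chi$.*

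Condition (i) says that $a_\alpha\in B^{|\alpha|-s-t}_{\infty,\infty}$ for $|\alpha|<s+t$, that $a_\alpha\in L^\infty$ for $|\alpha|=s+t$, and that $a_\alpha=0$ for $|\alpha|>s+t$.

Condition (iii) consists of two trace inequalities with function coefficients. In general they cannot be split into separate conditions on each coefficient (see §6). For $p=2$ we characterize them as follows.

**Theorem 2.** *Let $A=\sum_{|\alpha|\le k}\Gamma_\alpha\partial^\alpha$ with $k<s$ and $\Gamma_\alpha\in L^2_{\rm loc}$. Then $A:H^s\to L^2$ is bounded if and only if*
$$\Big\|\sum_\alpha(-\partial)^\alpha\Lambda^{-s}\big(1_Q\overline{\Gamma_\alpha}\,AP\big)\Big\|_2\le C\|AP\|_{L^2(Q)}\tag{1}$$
*for all cubes $Q$ of side $\ell(Q)\le1$ and all polynomials $P$ of degree at most $k$. The best constant in (1) is comparable to $\|A\|$.*

For $k=0$ this is the criterion of Kerman and Sawyer [KS].

Let $\mathfrak M_{s,p}$ be the class of $F\in L^p_{\rm loc}$ with $\int_e|F|^p\le C\operatorname{Cap}_{s,p}(e)$ for all compact $e$, where $\operatorname{Cap}_{s,p}$ is Bessel capacity. By the classical capacitary criterion [AH, §7.2], $F\in\mathfrak M_{s,p}$ exactly when $\|Fu\|_p\le C\|u\|_{H^s_p}$ for all test functions $u$.

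**Corollary 3.** *For all $s,t>0$ and $1<p<\infty$, a distribution $V$ is a multiplier from $H^s_p$ to $H^{-t}_p$ if and only if it is tempered and*
$$\Lambda^{-t}V\in\mathfrak M_{s,p},\qquad \Lambda^{-s}V\in\mathfrak M_{t,p'}.$$
*In particular, $V$ is form bounded with respect to $(-\Delta)^s$ if and only if $\Lambda^{-s}V\in\mathfrak M_{s,2}$.*

Condition (iii) is also capacitary for every $L$ when $s,t\le1$. Thus Theorem 1 includes the $L^p$ version of [MV4].

For the operators of [NS], take $p=2$ and $s=t=m\in\mathbb N$. Let $L_0=\sum_{|\alpha|=|\beta|=m}D^\alpha c_{\alpha\beta}D^\beta$ have bounded coefficients and satisfy
$$\operatorname{Re}\langle L_0u,\bar u\rangle\ge\delta\|\nabla^mu\|_2^2-C\|u\|_2^2,\qquad\delta>0.$$
Call $L_0+L$ *well defined* if its form on $C_c^\infty$ is sectorial and closable, and the closure has domain $H^m$. It then determines an m-sectorial operator in $L^2$. Put
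$$L^{(\lambda)}=\sum\lambda^{|\alpha|-2m}a_\alpha(x/\lambda)\,\partial^\alpha.$$

**Corollary 4.**

*(a) $L_0+zL$ is well defined for some $z\ne0$ if and only if $\mathcal N(L)<\infty$. It is then well defined for all small $z$.*

*(b) The relative form bound of $L$ with respect to $(-\Delta)^m$ is comparable to $\limsup_{\lambda\to\infty}\mathcal N(L^{(\lambda)})$. This quantity vanishes if and only if $L_0+zL$ is well defined for every $z\in\mathbb C$.*

*(c) The homogeneous inequality $|\langle Lu,v\rangle|\le C\|\nabla^mu\|_2\|\nabla^mv\|_2$ holds if and only if $\sup_{\lambda>0}\mathcal N(L^{(\lambda)})<\infty$.*

When $p\neq2$ and $A$ or $A'$ has positive order, Theorem 1 holds as stated, but I do not prove an analogue of the test (1).

### Method

The form of $L$ is the sum of two paraproducts and a diagonal part. The difficulty is to show that the two paraproducts cannot cancel each other. In a spline expansion they are the two triangular halves of a matrix indexed by a tree. Triangular truncation is unbounded in general, but we show that it is bounded on matrices of this kind.

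The proof combines a Schur complement recursion, Grothendieck's theorem, and an extension of the matrix Carleson embedding theorem of Culiuc and Treil [CT]. The use of a parameter in Lemma 6(a) comes from [CT], where it is credited to Nazarov. Averaging over grids is in the spirit of [NTV], and the projections in §5 are analogous to the matrix-weighted martingales of [BCTW].

## 2. Triangular truncation on trees

Let $\mathcal T$ be a finite rooted forest. Write $Q\le R$ if $Q$ equals $R$ or descends from it, and let $\operatorname{ch}R$ be the set of children of $R$. For a Hermitian matrix $V$, write $V[x]=x^*Vx$.

A *matrix measure* is a family $V_R=\sum_{Q\le R}v_Q$ in which the $v_Q$ are nonnegative $d\times d$ matrices. We denote the masses $v_Q$ by the corresponding lower-case letter, and call $V$ invertible if every $V_R$ is.

Fix linear maps $B_Q$ from $\mathbb C^d$ to Hilbert spaces, and vectors $g_Q$ in those spaces. Put
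$$O_R=\sum_{Q\le R}B_Q^*B_Q,\qquad G_R=\sum_{Q\le R}B_Q^*g_Q,\qquad\|g\|^2=\sum_Q\|g_Q\|^2.$$
In this section a sum over $S$ runs over $\operatorname{ch}R$.

**Lemma 5.** *Let $V$ be an invertible matrix measure with $v_R\ge B_R^*B_R$ for all $R$, and let $x_R=V_R^{-1}G_R$. Then*
$$\sum_R\Big((v_R-B_R^*B_R)[x_R]+\sum_SV_S[x_S-x_R]\Big)\le\|g\|^2 .$$

*Proof.* We have $V_Rx_R=B_R^*g_R+\sum_SV_Sx_S$. Expanding the squares therefore gives
$$(v_R-B_R^*B_R)[x_R]+\sum_SV_S[x_S-x_R]+\|g_R-B_Rx_R\|^2=\|g_R\|^2+\sum_SV_S[x_S]-V_R[x_R].$$
Sum over $R$. The last two terms telescope to a nonpositive number. ∎

In the next lemma $H$ has to dominate $O$ only on whole subtrees, and not mass by mass. This is essential for Theorem 7.

**Lemma 6.** *Let $H$ be an invertible matrix measure with $O_R\le C_0H_R$ for all $R$, and let $x_R=H_R^{-1}G_R$. The following hold with $C=C(d,C_0)$.*

*(a) If $M$ is a matrix measure with $M_R\le C_0H_R$ for all $R$, then $\sum_Rm_R[x_R]\le C\|g\|^2$.*

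*(b) $\sum_R\sum_SH_S[x_S-x_R]\le C\|g\|^2$.*

*Proof.* We may assume $C_0\ge1$.

(a) For $k=1,\dots,d$, apply Lemma 5 to $V^k=H+k(O+M)$. This gives
$$\sum_Rm_R[(V^k_R)^{-1}G_R]\le\|g\|^2.\tag{2}$$
Fix $R$ and let $X=H_R^{-1/2}(O_R+M_R)H_R^{-1/2}$, so that $0\le X\le2C_0I$. Expand in partial fractions:
$$\frac{d!\,\det(zI-X)}{\prod_{k=1}^d(1+kz)}=1-\sum_{k=1}^d\frac{c_k}{1+kz}.$$
The $c_k$ depend on $R$, but they are bounded in terms of $d$ and $C_0$. By the Cayley–Hamilton theorem, $I=\sum_k c_k(I+kX)^{-1}$. Hence $H_R^{-1}=\sum_kc_k(V_R^k)^{-1}$, and (a) follows from (2).

(b) Put $W=H+O$, $Y_R=W_R^{-1}H_R$ and $y_R=W_R^{-1}G_R=Y_Rx_R$. Lemma 5 gives
$$\sum_R\sum_SW_S[y_S-y_R]\le\|g\|^2.\tag{3}$$
Define masses by $m_R[x]=\sum_SW_S[(Y_S-Y_R)x]$. For fixed $x$ and $R$, apply Lemma 5 on the subtree with root $R$, with $V=W$, and with $h_Q^{1/2}$ and $h_Q^{1/2}x$ in place of $B_Q$ and $g_Q$. The result is $M_R[x]\le H_R[x]$. So (a) gives
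$$\sum_R\sum_SW_S[(Y_S-Y_R)x_R]\le C\|g\|^2.\tag{4}$$
Finally,
$$Y_S(x_S-x_R)=(y_S-y_R)-(Y_S-Y_R)x_R,$$
and $W_S[Y_Sz]=(H_SW_S^{-1}H_S)[z]\ge(1+C_0)^{-1}H_S[z]$. Thus (3) and (4) imply (b). ∎

Call a scalar matrix $T=(T_{QR})_{Q,R\in\mathcal T}$ *$d$-separable* if it satisfies two conditions. First, $T_{QR}=0$ whenever $Q$ and $R$ are incomparable. Second, there are row vectors $B_Q$ and column vectors $P_S$ of length $d$ such that
$$T_{QR}=B_QP_S\qquad\text{whenever }Q\le S\in\operatorname{ch}R,\tag{5}$$
and $T^*$ has a representation of the same kind.

**Theorem 7.** *If $T$ is $d$-separable, then*
$$\Big|\sum_{Q<R}T_{QR}\Big|\le C_d\,\|T\|_{\infty\to1},\qquad\text{where}\quad \|T\|_{\infty\to1}=\sup_{|\delta_Q|,|\varepsilon_R|\le1}\Big|\sum_{Q,R}\delta_QT_{QR}\varepsilon_R\Big| .$$
*The constant does not depend on the forest.*

*Proof.* Let $T^\triangle$ have entries $T_{QR}1_{Q<R}$.

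**Step 1.** We show that $\|T^\triangle\|_{2\to2}\le C_d$ if $T$ is Hermitian and $\|T\|_{2\to2}\le\frac12$.

Let $T_R$ be the compression of $T$ to $\{Q\le R\}$, and let $\mathcal B_Rx=(B_Qx)_{Q\le R}$. Define
$$H_R=\mathcal B_R^*(I+T_R)^{-1}\mathcal B_R,\qquad q_R=\sum_SP_S^*H_S .$$
Then $\frac23O_R\le H_R\le2O_R$, and
$$H_R[x]=\max_f\big\{2\operatorname{Re}f^*\mathcal B_Rx-(I+T_R)[f]\big\}.$$
Fix the coordinate $z=f_R$ and maximize first over the subtrees rooted at the children of $R$. These subtrees do not interact, so (5) gives
$$\begin{aligned}H_R[x]&=\max_z\Big\{2\operatorname{Re}\bar zB_Rx-(1+T_{RR})|z|^2+\sum_SH_S[x-zP_S]\Big\}\\
&\ge\sum_SH_S[x]+\max_z\Big\{2\operatorname{Re}\bar z(B_R-q_R)x-\tfrac32|z|^2\Big\}\\
&=\sum_SH_S[x]+\tfrac23|(B_R-q_R)x|^2 .\end{aligned}$$
Thus $H$ is a matrix measure, and $\sum_{Q\le R}|(B_Q-q_Q)x|^2\le\frac32H_R[x]$. Also, $\sum_SO_S[P_S]=\sum_{Q<R}|T_{QR}|^2\le\frac14$. Consequently
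$$O_R\le\tfrac32H_R,\qquad\sum_{Q\le R}q_Q^*q_Q\le6H_R,\qquad\sum_SH_S[P_S]\le\tfrac12.\tag{6}$$

To make $H$ invertible, add $\epsilon I$ to each of its masses and redefine $q_R$ accordingly. This changes $q_R$ by $O(\epsilon)$, and now $H_R\ge\epsilon I$. So for small $\epsilon$, (6) remains true with its constants doubled.

Given $g$, let $x_R=H_R^{-1}G_R$. By (5),
$$((T^\triangle)^*g)_R=\sum_SP_S^*G_S=q_Rx_R+\sum_SP_S^*H_S(x_S-x_R).$$
By Cauchy–Schwarz and (6), the squared modulus of this is at most
$$2|q_Rx_R|^2+2\sum_SH_S[x_S-x_R].$$
Sum over $R$ and use Lemma 6(a) with $m_R=q_R^*q_R$, together with Lemma 6(b). This completes Step 1.

**Step 2.** Grothendieck's theorem, in its factorization form [P, §2], gives probability vectors $\mu,\nu$ such that
$$\Big|\sum\delta_QT_{QR}\varepsilon_R\Big|\le K_G\|T\|_{\infty\to1}\|\delta\|_{\ell^2(\nu)}\|\varepsilon\|_{\ell^2(\mu)}\qquad\text{for all }\delta,\varepsilon.$$
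At the cost of a factor $2$, we may take $\mu$ and $\nu$ strictly positive. The matrix $\widetilde T_{QR}=T_{QR}/\sqrt{\nu_Q\mu_R}$ is then $d$-separable, with $\|\widetilde T\|_{2\to2}\le2K_G\|T\|_{\infty\to1}$.

The Hermitian matrices $\operatorname{Re}\widetilde T$ and $\operatorname{Im}\widetilde T$ are $2d$-separable. Step 1 therefore gives $\|\widetilde T^\triangle\|_{2\to2}\le C_d\|T\|_{\infty\to1}$. Apply this to the unit vectors $\sqrt\mu$ and $\sqrt\nu$. ∎

## 3. The paraproduct of a bounded operator is bounded

From here until the last step of §4, the coefficients of $L$ are smooth and bounded together with all their derivatives. No constant depends on this assumption.

### Littlewood–Paley decomposition

Fix an integer $b\ge N+s+t+n+8$, and put $\kappa=b-n-4$. Let $\chi_j=\chi(b^{-j}D)$, $u_0=\chi_0u$, and $u_j=(\chi_j-\chi_{j-1})u$ for $j\ge1$. The spectrum of $u_j$ lies in $|\xi|\le2b^j$, and also in $|\xi|\ge b^{j-1}$ if $j\ge1$.

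Let $\mathcal M$ be the Hardy–Littlewood maximal operator. The Littlewood–Paley and Fefferman–Stein inequalities [St] give
$$\|u\|_{H^s_p}\approx\Big\|\Big(\sum_jb^{2js}|u_j|^2\Big)^{1/2}\Big\|_p\approx\Big\|\Big(\sum_jb^{2js}(\mathcal Mu_j)^2\Big)^{1/2}\Big\|_p.\tag{7}$$
We use a standard consequence. If $|\partial^\gamma w^j|\le b^{j|\gamma|}F_j$ for all $|\gamma|\le\kappa$, then
$$\Big\|\sum_jw^j\Big\|_{H^s_p}\lesssim\Big\|\Big(\sum_jb^{2js}F_j^2\Big)^{1/2}\Big\|_p.\tag{8}$$
Indeed, the $i$-th Littlewood–Paley piece of $w^j$ is bounded by $C\min(1,b^{(j-i)\kappa})\mathcal MF_j$, and $0<s<\kappa$. The same statements hold for $H^t_{p'}$.

Let $\mathcal S_c$ be the dense class of Schwartz functions with compact spectrum. For $u\in\mathcal S_c$, only finitely many $u_j$ are nonzero.

### Spline decomposition

For $y\in\mathbb R^n$ and $j\ge0$, let $\mathcal Q_j^y$ consist of the cubes $Q=z_Q+b^{-j}[0,1)^n$ with $z_Q\in y+b^{-j}\mathbb Z^n$. Their union $\mathcal Q^y$ is a forest under inclusion.

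Let $\beta$ be the $b$-fold convolution power of $b1_{[0,1/b]}$, and let $\varphi(x)=\prod_l\beta(x_l)$. Then $\varphi\in C^{b-2}$, and $\widehat\varphi$ has no zeros in $|\xi|<2\pi b$. The function $\varphi_Q=\varphi((\cdot-z_Q)/\ell(Q))$ vanishes outside $Q$. On each child of $Q$ it is a polynomial of degree less than $b$ in each variable.

For $u\in\mathcal S_c$, define $f_j$ by $\widehat f_j(\xi)=\widehat u_j(\xi)/\widehat\varphi(b^{-j}\xi)$, and set
$$u_Q=f_j(z_Q)\varphi_Q\quad(Q\in\mathcal Q^y_j),\qquad u_j^y=\sum_{Q\in\mathcal Q_j^y}u_Q .$$
The function $f_j$ is the convolution of $u_j$ with a dilate of a fixed Schwartz function. Hence $|\partial^\delta f_j(z_Q)|\lesssim b^{j|\delta|}\inf_Q\mathcal Mu_j$, and so
$$|\partial_x^\gamma\partial_y^\delta u_j^y(x)|\lesssim b^{j(|\gamma|+|\delta|)}\mathcal Mu_j(x)\qquad(|\gamma|\le\kappa,\ |\delta|\le n+1).\tag{9}$$
As a function of $y$, $u^y_j$ is $b^{-j}\mathbb Z^n$-periodic, with mean $b^{jn}\varphi(b^j\cdot)*f_j=u_j$. By (9), its Fourier series satisfies
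$$u_j^y=\sum_{k\in\mathbb Z^n}e^{2\pi\mathrm ib^jk\cdot y}u_{j,k},\qquad u_{j,0}=u_j,\qquad|\partial^\gamma u_{j,k}|\lesssim\frac{b^{j|\gamma|}\mathcal Mu_j}{(1+|k|)^{n+1}}.\tag{10}$$

Define the paraproduct
$$\Pi_L(u,v)=\sum_{j\ge i+2}\langle Lu_i,v_j\rangle .$$

**Proposition 8.** *For $u,v\in\mathcal S_c$, we have $|\Pi_L(u,v)|\lesssim\|L\|\,\|u\|_{H^s_p}\|v\|_{H^t_{p'}}$.*

*Proof.* Normalize the three norms on the right to be $1$, and fix $y$. Let $\mathcal T\subset\mathcal Q^y$ consist of finitely many unit cubes and finitely many generations of their descendants. Put $T_{QR}=\langle Lu_R,v_Q\rangle$.

Since $L$ is local, $T_{QR}=0$ for disjoint cubes. If $Q\le S\in\operatorname{ch}R$, then $T_{QR}=\int(LP_S)v_Q$, where $P_S$ is the polynomial that equals $u_R$ on $S$. This has the form (5). So does $\overline{T_{RQ}}=\int\overline{Lu_Q}\,\overline{v_R}$, because $\overline{v_R}$ is a polynomial on $S$. Thus $T$ is $b^n$-separable.

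By (7)–(9), $\|\sum\varepsilon_Ru_R\|_{H^s_p}\lesssim1$ whenever $|\varepsilon_R|\le1$, and likewise for $v$. Hence $\|T\|_{\infty\to1}\lesssim1$. Apply Theorem 7 and let $\mathcal T$ exhaust $\mathcal Q^y$. We obtain
$$\Big|\sum_{j>i}\langle Lu_i^y,v_j^y\rangle\Big|\lesssim1 .$$
Averaging over $y\in[0,1]^n$ and using (10) gives
$$\Big|\sum_{r\ge1}\sum_{l\in\mathbb Z^n}Z_{r,l}\Big|\lesssim1,\qquad\text{where}\quad Z_{r,l}=\sum_i\langle Lu_{i,-b^rl},v_{i+r,l}\rangle.\tag{11}$$
With independent random signs $\varepsilon_i$,
$$Z_{r,l}=\mathbb E\Big\langle L\sum_i\varepsilon_iu_{i,-b^rl},\ \sum_i\varepsilon_iv_{i+r,l}\Big\rangle .$$
So (7), (8) and (10) give $|Z_{r,l}|\lesssim(1+b^r|l|)^{-n-1}$. The terms of (11) with $l\ne0$, together with $Z_{1,0}$, therefore have bounded sum. The remaining terms add up to $\Pi_L(u,v)$. ∎

## 4. Proof of Theorem 1

Write $\|F\|_{q,Q}=(|Q|^{-1}\int_Q|F|^q)^{1/q}$, and put
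$$K_{\rm bmo}(L)=\sum_{|\alpha|=s}\|\Gamma_\alpha\|_{\rm bmo},\qquad K_{\rm Mor}(A)=\max_{|\alpha|<s}\ \sup_{\ell(Q)\le1}\ell(Q)^{s-|\alpha|}\|\Gamma_\alpha\|_{p,Q}.$$
Let $K_*(L)=K(L)+K_{\rm bmo}(L)+K_{\rm Mor}(A)$.

**Lemma 9.** *Let $A$ have order $k<s$ and coefficients in $L^p_{\rm loc}$. Suppose that $\|AP\|_{L^p(Q)}\le C_0\|u\|_{H^s_p}$ whenever $\ell(Q)\le1$ and $u\in C_c^\infty$ coincides on $Q$ with a polynomial $P$ of degree at most $k$. Then $K_{\rm Mor}(A)\lesssim C_0$. In particular, $K_{\rm Mor}(A)\lesssim\|A\|$.*

*Proof.* Take $P=(x-z_Q)^\alpha$, where $z_Q$ is a corner of $Q$, and let $u$ be $P$ times a cutoff at scale $\ell(Q)$. This gives $\|AP\|_{p,Q}\lesssim C_0\ell(Q)^{|\alpha|-s}$. Since
$$AP=\alpha!\,\Gamma_\alpha+\sum_{\gamma<\alpha}c_{\alpha\gamma}(x-z_Q)^{\alpha-\gamma}\Gamma_\gamma,$$
the claim follows by induction on $|\alpha|$. ∎

**Lemma 10.** $K_*(L)\lesssim\|L\|$.

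*Proof.* Let $\|L\|=1$, $\lambda\ge1$, $\Lambda_\lambda=(\lambda^2-\Delta)^{1/2}$ and $e_\eta(x)=e^{\mathrm i\eta\cdot x}$. Let $w\in\mathcal S$ have spectrum in $|\xi|\le\lambda$. For $|\eta|\le\lambda$, Bernstein's inequality and Mikhlin's theorem give
$$|\langle L(e_\eta w),e_{-\eta}v\rangle|\le\|e_\eta w\|_{H^s_p}\|e_{-\eta}v\|_{H^t_{p'}}\lesssim\lambda^s\|w\|_p\|\Lambda_\lambda^tv\|_{p'}.$$
The pairing on the left is the polynomial $\sum_\gamma(\mathrm i\eta)^\gamma\langle L_\gamma w,v\rangle$ in $\eta$, where $L_\gamma=\sum_{\alpha\ge\gamma}\binom\alpha\gamma a_\alpha\partial^{\alpha-\gamma}$. Estimating its coefficients gives $\|\Lambda_\lambda^{-t}L_\gamma w\|_p\lesssim\lambda^{s-|\gamma|}\|w\|_p$. By descending induction on $|\alpha|$,
$$\|\Lambda_\lambda^{-t}(a_\alpha w)\|_p\lesssim\lambda^{s-|\alpha|}\|w\|_p.\tag{12}$$

Let $\sigma$ be a symbol with $|\partial^\gamma\sigma(\zeta)|\le C_\gamma(\lambda+|\zeta|)^{-t-|\gamma|}$ for all $\gamma$. The symbols
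$$\sigma_y(\zeta)=(2\pi)^{-n}\int\chi(\xi)\sigma(\zeta-\lambda\xi)e^{\mathrm iy\cdot\xi}\,d\xi$$
satisfy the same estimates with an extra factor $(1+|y|)^{-n-1}$. Taking Fourier transforms shows that
$$w\,\sigma(D)a_\alpha=\int\sigma_y(D)\big(a_\alpha\, w(\cdot-y/\lambda)\big)\,dy .$$
By (12) and Mikhlin's theorem,
$$\|w\,\sigma(D)a_\alpha\|_p\lesssim\lambda^{s-|\alpha|}\|w\|_p.\tag{13}$$

For a cube $Q$ of side $1/\lambda$, choose $w$ as above with $|w|\ge1$ on $Q$ and $\|w\|_p\lesssim\lambda^{-n/p}$. First take $\sigma(\zeta)=\lambda^{-t}\chi(\zeta/\lambda)$. The function on the left of (13) has spectrum in $|\xi|\le3\lambda$, so Bernstein's inequality gives $K(L)\lesssim1$.

Consequently $\|(\Gamma_\alpha)_j\|_\infty\lesssim b^{j(s-|\alpha|)}$. Summing over $j$, the function $F=\chi(D/\lambda)\Gamma_\alpha$ satisfies the following:

- if $|\alpha|<s$, then $\|F\|_\infty\lesssim\lambda^{s-|\alpha|}$;
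- if $|\alpha|=s$, then $\|\nabla F\|_\infty\lesssim\lambda$, and also $\|F\|_\infty\lesssim1$ when $\lambda=1$.

Next take $\sigma(\zeta)=(1+|\zeta|^2)^{-t/2}(1-\chi(\zeta/\lambda))$. Then (13) gives $\|\Gamma_\alpha-F\|_{p,Q}\lesssim\lambda^{s-|\alpha|}$. Together with the bounds on $F$, this controls $K_{\rm Mor}$ and $K_{\rm bmo}$. ∎

The next lemma is an estimate of Fefferman–Phong type (compare [F]). Put $\omega_i(x)=b^{in}(1+b^i|x|)^{-n-1}$. Note that $\omega_i*\omega_j\lesssim\omega_i$ for $j\ge i$.

**Lemma 11.** *Let $r>0$, and suppose $\|\Gamma\|_{p,Q}\le\ell(Q)^{-r}$ whenever $\ell(Q)\le1$. Then for $f,h\ge0$,*
$$\sum_{j\ge i\ge0}b^{i-j}b^{-ir}\int|\chi_{j+2}\Gamma|\,(\omega_i*f)\,h\lesssim\|f\|_p\|h\|_{p'}.$$

*Proof.* Choose $\theta\in(0,1)$ with $\theta r<1$, and let $q=p/(1-\theta)$. The hypothesis gives $\|\chi_{j+2}\Gamma\|_\infty\lesssim b^{jr}$. By Minkowski's inequality it also gives $\|\chi_{j+2}\Gamma\|_{p,R}\lesssim b^{kr}$ for $R\in\mathcal Q^0_k$. Hence $\|\chi_{j+2}\Gamma\|_{q,R}\lesssim b^{jr\theta+kr(1-\theta)}$. It follows that
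$$V_i:=b^{-ir}\sum_{j\ge i}b^{i-j}|\chi_{j+2}\Gamma|\qquad\text{satisfies}\qquad\|V_i\|_{q,R}\lesssim b^{-(i-k)r(1-\theta)} .$$

For $Q\in\mathcal Q_i^0$, put $\mu_Q=\int_QV_ih$ and $c_Q=\inf_Q\mathcal Mf$. Let $h^*=(\mathcal M(h^{q'}))^{1/q'}$. By Hölder's inequality,
$$\sum_{Q\subseteq R}\mu_Q=\sum_{i\ge k}\int_RV_ih\lesssim|R|\,\|h\|_{q',R}\lesssim\int_Rh^* .$$
Since $\omega_i*f\lesssim c_Q$ on $Q$, it suffices to bound $\sum c_Q\mu_Q$. Apply the last inequality to the maximal cubes with $c_R>\tau$:
$$\sum_Qc_Q\mu_Q=\int_0^\infty\sum_{c_Q>\tau}\mu_Q\,d\tau\lesssim\int_0^\infty\int_{\{\mathcal Mf>\tau\}}h^*\,dx\,d\tau=\int\mathcal Mf\cdot h^*.$$
This is $\lesssim\|f\|_p\|h\|_{p'}$, because $q'<p'$. ∎

**Lemma 12.** *For $u,v\in\mathcal S_c$,*
$$|\Pi_L(u,v)-\langle Au,\Lambda^tv\rangle|+\sum_{|i-j|\le1}|\langle Lu_i,v_j\rangle|\lesssim K_*(L)\|u\|_{H^s_p}\|v\|_{H^t_{p'}}.$$

*Proof.* Put $f=|\Lambda^su|$ and $g=\Lambda^tv$. We treat each $\alpha$ separately and write $r=s-|\alpha|$.

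If $i\le j+1$, the product $v_j\,\partial^\alpha u_i$ has spectrum in $|\xi|\le b^{j+2}$. In the pairing we may therefore replace $a_\alpha$ by $\chi_{j+2}a_\alpha$, which gives
$$|\langle a_\alpha\partial^\alpha u_i,v_j\rangle|\lesssim K(L)\,b^{(j-i)r}\int b^{is}\mathcal Mu_i\cdot b^{jt}|v_j| .\tag{14}$$
By Cauchy–Schwarz, Hölder and (7), this bounds the sum over $|i-j|\le1$. It remains to estimate the first term.

*Case $r<0$.* The factor $b^{(j-i)r}$ in (14) decays geometrically. So the same argument bounds the contribution of $\alpha$ to $\Pi_L$.

*Case $r=0$.* The product $(\chi_{j-2}\partial^\alpha u)v_j$ has spectrum in $\frac34b^{j-1}\le|\xi|\le3b^j$. The contribution of $\alpha$ to $\Pi_L$ is therefore
$$\sum_{j\ge2}\int\psi_j(b^{-j}D)\Gamma_\alpha\cdot\chi_{j-2}\partial^\alpha u\cdot\widetilde\psi_j(b^{-j}D)g,$$
where $\psi_j$ and $\widetilde\psi_j$ are supported in a fixed annulus and are bounded in every $C^k$ uniformly in $j$. This is a classical BMO paraproduct. It is bounded on $L^2$ by Carleson's lemma and has a Calderón–Zygmund kernel [St, Chs. IV and VII]. So it is at most $C\|\Gamma_\alpha\|_{\rm BMO}\|\partial^\alpha u\|_p\|g\|_{p'}$.

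*Case $r>0$.* Let $w^i=\partial^\alpha u_i$, so that
$$|w^i|+b^{-i}|\nabla w^i|\lesssim b^{-ir}\,\omega_i*f .$$
The contribution of $\alpha$ to $\Pi_L(u,v)-\langle Au,g\rangle$ equals
$$\sum_{j\ge i+2}\langle\chi_{j+2}\Gamma_\alpha,C_{ij}\rangle-\sum_i\langle\chi_{i+2}\Gamma_\alpha,\ w^i\chi_{i+1}g\rangle,\tag{15}$$
where $C_{ij}=\Lambda^t(w^i\Lambda^{-t}g_j)-w^ig_j$.

As a bilinear expression in $(w^i,g_j)$, $C_{ij}$ has the symbol
$$(1+|\xi+\eta|^2)^{t/2}(1+|\eta|^2)^{-t/2}-1,$$
which vanishes at $\xi=0$. The relevant frequencies satisfy $|\xi|\le b^{j-1}/4$ and $b^{j-1}\le|\eta|\le2b^j$. There, by Taylor's formula, the symbol equals $b^{-j}\xi\cdot\tau_j(b^{-j}\xi,b^{-j}\eta)$, with $\tau_j$ in a bounded subset of $C_c^\infty(\mathbb R^{2n};\mathbb C^n)$. Hence
$$|C_{ij}|\lesssim b^{-j}(\omega_j*|\nabla w^i|)(\omega_j*|g_j|)\lesssim b^{i-j}b^{-ir}(\omega_i*f)\,\mathcal Mg .$$
Also $|w^i\chi_{i+1}g|\lesssim b^{-ir}(\omega_i*f)\mathcal Mg$. Lemma 11 with $h=\mathcal Mg$ now bounds both sums in (15). ∎

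**Proof of Theorem 1 for smooth coefficients.** Proposition 8 and Lemmas 10 and 12 give
$$|\langle Au,\Lambda^tv\rangle|\lesssim\|L\|\,\|u\|_{H^s_p}\|\Lambda^tv\|_{p'},$$
so $\|A\|\lesssim\|L\|$. Everything applies equally to $L':H^t_{p'}\to H^{-s}_{p'}$, which has the same norm as $L$. Together with Lemma 10, this proves $\mathcal N(L)\lesssim\|L\|$.

Conversely, Bernstein's inequality gives $K(L')\lesssim K(L)$. With Lemma 9 we get $K_*(L)+K_*(L')\lesssim\mathcal N(L)$. Now
$$\langle Lu,v\rangle=\Pi_L(u,v)+\Pi_{L'}(v,u)+\sum_{|i-j|\le1}\langle Lu_i,v_j\rangle .$$
Lemma 12, applied to $L$ and to $L'$, yields $\|L\|\lesssim\mathcal N(L)$.

**General coefficients.** Suppose $\|L\|<\infty$. Apply $L$ to all translates of smoothly truncated monomials. Induction on $|\alpha|$ shows that the translates of $a_\alpha$ form a bounded set in $\mathcal D'$. Hence $a_\alpha$ is tempered, and $\chi(D/\lambda)a_\alpha$ is bounded with all its derivatives. The latter is also true if instead $\mathcal N(L)<\infty$, by (i).

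In either case, let $L_\lambda$ have the coefficients $\chi(D/\lambda)a_\alpha$. It is an average of translates of $L$ against a kernel of fixed $L^1$ norm. Therefore $\|L_\lambda\|\lesssim\|L\|$ and $\mathcal N(L_\lambda)\lesssim\mathcal N(L)$.

We have proved that $\|L_\lambda\|\approx\mathcal N(L_\lambda)$. As $\lambda\to\infty$ the coefficients converge in $\mathcal S'$, and all the bounds pass to the limit. For the membership of the limits in $\mathrm{bmo}$, $L^p_{\rm loc}$ and $L^{p'}_{\rm loc}$, use weak compactness together with the uniform bounds on $K_{\rm bmo}$ and $K_{\rm Mor}$. ∎

## 5. Proof of Theorem 2

By duality, (1) says that
$$\Big|\int_QAu\,\overline{AP}\Big|\le C\|AP\|_{L^2(Q)}\|u\|_{H^s}\qquad(u\in C_c^\infty).\tag{16}$$
This clearly holds with $C=\|A\|$.

Conversely, assume (16) with $C=1$. By mollification it extends to $u\in C_c^\kappa$. Lemma 9 gives $K_{\rm Mor}(A)\lesssim1$.

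Fix a grid $\mathcal Q^y$, and put $\phi_R=\ell(R)^{s-n/2}\varphi_R$. By (8),
$$\Big\|\sum c_R\phi_R\Big\|_{H^s}\lesssim\|c\|_{\ell^2}.\tag{17}$$
Let $(\cdot,\cdot)$ be the $L^2$ inner product. We claim that
$$\sum_{R\in\mathcal Q^y}|(g,A\phi_R)|^2\lesssim\|g\|_2^2\qquad(g\in L^2).\tag{18}$$

Let $E_R$ be the orthogonal projection onto $\{1_RAP:\deg P\le k\}$, and let $E_j=\sum_{R\in\mathcal Q_j^y}E_R$. The projections $E_j$ increase with $j$. In the term of (18) indexed by $R$, split $g=E_Rg+(g-E_Rg)$.

**The terms $E_Rg$.** Take a finite forest as in Proposition 8, and identify $\mathbb C^d$ with the polynomials of degree at most $k$. For $Q$ in the last generation, put $B_QP=1_QAP$ and $g_Q=1_Qg$. For all other $Q$, put $B_Q=0$ and $g_Q=0$. Then $O_R[P]=\|AP\|_{L^2(R)}^2$.

Define $m_R[P]=|(AP,A\phi_R)|^2$. Apply (16) on the cube $R$ to $u=\sum_{Q\le R}c_Q\phi_Q$ and use (17). This gives $M_R\lesssim O_R$.

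Now apply Lemma 6(a), with $H$ obtained from $O$ by adding $\epsilon I$ to each mass. Since $G_R$ lies in the range of $O_R$, the vector $H_R^{-1}G_R$ converges as $\epsilon\to0$ to a solution $P_R$ of $O_RP_R=G_R$. These are the normal equations for $1_RAP_R=E_Rg$. Letting the forest exhaust the grid, we obtain
$$\sum_R|(E_Rg,A\phi_R)|^2\lesssim\|g\|_2^2 .$$

**The terms $g-E_Rg$.** Let $R\in\mathcal Q_i^y$ and $j\ge i$. On each $Q\in\mathcal Q_j^y$ inside $R$, let $P$ be the Taylor polynomial of $\phi_R$ of degree $k$ at $z_Q$. Then
$$|\partial^\alpha(\phi_R-P)|\lesssim b^{i-j}\ell(R)^{s-n/2-|\alpha|}\quad\text{on }Q\qquad(|\alpha|\le k).$$
Therefore
$$\|(I-E_j)A\phi_R\|_2\lesssim b^{i-j}\sum_\alpha\ell(R)^{s-|\alpha|}\|\Gamma_\alpha\|_{2,R}\lesssim b^{i-j},$$
and the function $(I-E_j)A\phi_R$ vanishes outside $R$. It follows that
$$\begin{aligned}|(g-E_Rg,A\phi_R)|^2&=\Big|\sum_{j\ge i}\big((E_{j+1}-E_j)g,\ (I-E_j)A\phi_R\big)\Big|^2\\&\lesssim\sum_{j\ge i}b^{i-j}\|(E_{j+1}-E_j)g\|_{L^2(R)}^2 .\end{aligned}$$
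Summing over $R$ and $i$ gives at most $C\|g\|_2^2$, by orthogonality. This proves (18).

**Conclusion.** By duality, (18) gives $\|A\sum c_R\phi_R\|_2\lesssim\|c\|_{\ell^2}$, uniformly in $y$. For $u\in\mathcal S_c$, the function $u^y=\sum_ju_j^y$ of §3 has the form $\sum c_R\phi_R$, with
$$\|c\|_{\ell^2}^2\lesssim\sum_jb^{2js}\|\mathcal Mu_j\|_2^2\lesssim\|u\|_{H^s}^2 .$$
Since $Au=\int_{[0,1]^n}Au^y\,dy$, Minkowski's inequality gives $\|Au\|_2\lesssim\|u\|_{H^s}$. Fatou's lemma extends this to all Schwartz functions. ∎

## 6. The corollaries and an example

**Proof of Corollary 3.** For $L=V$, condition (ii) is empty, and (iii) is the stated pair of conditions. It remains to see that (iii) implies (i). By Lemma 9, $\|\Lambda^{-t}V\|_{p,Q}\lesssim\ell(Q)^{-s}$ for $\ell(Q)\le1$. The kernel of $\Lambda^t\chi(D/\lambda)$ is bounded by $C\lambda^{t+n}(1+\lambda|x|)^{-n-t}$. Summing over cubes of side $1/\lambda$ gives $\|\chi(D/\lambda)V\|_\infty\lesssim\lambda^{s+t}$. ∎

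**Proof of Corollary 4.** By a change of variables, $\|L^{(\lambda)}\|$ is the norm of the form of $L$ with respect to the norm $\|\Lambda_\lambda^mu\|_2$. Moreover,
$$\|\Lambda_\lambda^mu\|_2^2\approx\|\nabla^mu\|_2^2+\lambda^{2m}\|u\|_2^2 .$$
Theorem 1 gives $\|L^{(\lambda)}\|\approx\mathcal N(L^{(\lambda)})$, uniformly in $\lambda$. Letting $\lambda\to0$ proves (c). Letting $\lambda\to\infty$ and polarizing proves the first statement of (b).

If the relative bound of $zL$ is less than $\delta$, then the form of $L_0+zL$ is bounded on $H^m$ and satisfies a Gårding inequality. So $L_0+zL$ is well defined. This gives the sufficiency statements in (a) and (b).

If $L_0+zL$ is well defined for some $z\ne0$, its form is bounded on $H^m$ by the closed graph theorem. Hence $\mathcal N(L)<\infty$.

If it is well defined for all $z$, use the lower bound on the real part of the form at $z=\pm M$ and $z=\pm\mathrm iM$. This gives
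$$M|\langle Lu,\bar u\rangle|\le C\|\nabla^mu\|_2^2+C_M\|u\|_2^2$$
for every $M>0$, with $C$ independent of $M$. So the relative bound is zero. ∎

**The termwise conditions are not necessary.** The following example adapts an observation of Maz'ya and Shaposhnikova [MS, Ch. 10]. In $\mathbb R^3$ write $x=(x',x_3)$, and let
$$\Gamma(x)=|x'|^{-1}\big|\log|x'|\big|^{-3/4}1_{|x'|<1/2},\qquad a=(1-\Delta)\Gamma,\qquad L=a\,\partial_3 .$$
Take $s=t=p=2$. Then $A=-A'=\Gamma\partial_3$, and $\Gamma\in L^2(\mathbb R^2)$ as a function of $x'$.

Condition (i) follows from Bernstein's inequality, and (ii) is trivial. The quantity $\tau^2\int_{\mathbb R^2}(1+\tau^2+|\xi'|^2)^{-2}d\xi'$ is bounded in $\tau$, so
$$\sup_{x'}\|\partial_3u(x',\cdot)\|_{L^2(\mathbb R)}\lesssim\|u\|_{H^2}.$$
This gives (iii). Hence $L:H^2\to H^{-2}$ is bounded.

On the other hand, let $u$ be a fixed cutoff near the origin times $\min(\log(1/|x'|),k)$. For large $k$ we have $\|u\|_{H^1}^2\approx k$, whereas $\|\Gamma u\|_2^2\gtrsim k^{3/2}$. By Corollary 3, $a$ is not a multiplier from $H^1$ to $H^{-2}$.

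Thus the termwise multiplier hypothesis of [NS] is not necessary for form boundedness, and (iii) cannot be replaced by the conditions $\Gamma_\alpha\in\mathfrak M_{s-|\alpha|,p}$ and their counterparts for $L'$.
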